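\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{thmtools,thm-restate}
\usepackage{hyperref}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\renewcommand{\P}{\mathbf{P}}
\renewcommand{\O}{\mathscr{O}}
\renewcommand{\H}{{\rm H}}
\newcommand{\CH}{{\rm CH}}
\newcommand{\DM}{{\rm DM}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\spec}{{\rm Spec}}
\newcommand{\gr}{{\rm gr}}
\newcommand{\et}{{\rm\acute{e}t}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\KM}{\mathbf{K}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\ol}[1]{\overline{#1}}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
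\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{subsection}

\title{Algebraic cycles on Henselian schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Henselization of a smooth projective family along a fiber is an algebraic tubular neighborhood of that fiber. The analogue of Grothendieck's existence theorem is known to fail for coherent sheaves on such a neighborhood.

We prove an existence theorem for cycles, in every codimension and in both equal and mixed characteristic. If a rational cycle class on the fiber lifts to the Milnor $K$-cohomology of the Henselization, then it is algebraically equivalent to the restriction of an algebraic cycle on the family. Over a finite residue field the class itself lifts, which gives a complete cohomological obstruction to lifting cycles. It follows that the variational Hodge conjecture and its $p$-adic and crystalline analogues are equivalent to their Henselian forms.
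\end{abstract}
\tableofcontents

\section{Introduction}

\subsection{Motivation}

Let $X$ be smooth and projective over a Henselian regular local ring, with closed fiber $X_0$. The Henselization $X^h$ of $X$ along $X_0$ lies between $X$ and its formal completion. To use it in deformation theory, one needs to know that an object on $X_0$ which has been deformed to $X^h$ also deforms to $X$.

This problem is most pressing for algebraic cycles, where no formal existence theorem is available. The variational Hodge conjecture predicts which cycle classes on $X_0$ lift to $X$. Bloch, Esnault and Kerz \cite{BEKp} proposed to attack it in two steps: deform the class to a neighborhood of $X_0$, and then algebraize. They carried out the first step for infinitesimal neighborhoods. In this paper we carry out the second step for Henselian neighborhoods.

\subsection{Results}

All Chow groups and $K$-groups have rational coefficients. Let $\K_r$ be the $r$th Milnor $K$-sheaf. Following Bloch's formula $\CH^r(X_0)=\H^r(X_0,\K_r)$, we put
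$$\CH^r(X^h)=\H^r(X^h,\K_r),$$
using the h-\'etale topology of \cite{Dev}; see Section~\ref{sec:cycles}. For example, a \v{C}ech cocycle of symbols of units in the Henselized coordinate rings of an affine cover defines such a class. There are restriction maps
$$\CH^r(X)\to\CH^r(X^h)\to\CH^r(X_0).$$

\begin{restatable*}[Henselian existence theorem for cycles]{theorem}{thmmain}\label{thm:main}
Let $X$ be smooth and projective over a Henselian regular local ring $A$, and let $r\ge0$. For every $\alpha\in\CH^r(X^h)$ there is a class $\zeta\in\CH^r(X)$ such that $\zeta|_{X_0}$ and $\alpha|_{X_0}$ are algebraically equivalent.
\end{restatable*}

The ring $A$ may have any characteristic and any residue field, and need not be complete or excellent. Let $\K_r^{\rm rel}$ be the kernel of the surjection $\K_{r,X^h}\to\K_{r,X_0}$. Its connecting map gives an obvious obstruction to lifting a cycle. Over rings such as $\Z_p$ or $\mathbf{F}_q[[t]]$, there is no other:

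\begin{restatable*}{corollary}{corfinite}\label{cor:finite}
In Theorem~\ref{thm:main}, suppose that the residue field of $A$ is algebraic over a finite field. Then the sequence
$$\CH^r(X)\to\CH^r(X_0)\to\H^{r+1}(X^h,\K_r^{\rm rel})$$
is exact.
\end{restatable*}

For the conjectures on deformation of cycle classes we obtain:

\begin{restatable*}{corollary}{corvar}\label{cor:var}
In Theorem~\ref{thm:main}, the groups $\CH^r(X)$ and $\CH^r(X^h)$ have the same image in any Weil cohomology of $X_0$. Hence each of the following is equivalent, for each $X$, to the statement obtained by asking only for a lift to $X^h$:
\begin{enumerate}[(i)]
\item the variational Hodge conjecture \cite[Conjecture 1.1]{BEKp};
\item the $p$-adic variational Hodge conjecture \cite[Conjecture 1.2]{BEKp};
\item the crystalline variational Tate conjecture \cite{Mor}, in its form over $k[[t]]$.
\end{enumerate}
\end{restatable*}

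We also deduce a Lefschetz theorem for the Henselization along a hyperplane section (Corollary~\ref{cor:lef}).

The proof has two parts. A Henselian class is assembled from data on finitely many \'etale $X$-schemes. We use this in Section~\ref{sec:alg} to obtain it from a class of weight zero on the specialization of an auxiliary motive $M$. This motive is mixed and may have bad reduction, but it is built from the cohomology of projective varieties {\it without Tate twists}. In Section~\ref{sec:lift} we show that, for any such $M$, the classes of weight zero are spanned by classes from the generic fiber and classes in the image of monodromy. The former give algebraic cycles on $X$. The latter contribute only algebraically trivial cycles, because $X$ has good reduction. The geometric input is de Jong's theorem on alterations and the Hodge index theorem for divisors.

\subsection{Earlier work and remaining difficulties}

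Existence theorems on Henselian schemes have so far concerned coherent sheaves. Kato \cite{Kato} and Devadas \cite{GHGA} showed that coherent subsheaves of algebraizable sheaves are algebraizable. In particular, closed Henselian subschemes of $X^h$ are algebraic. This does not apply to a $K$-cohomology class, which is only given by local data and gluing relations.

For such data the known results in characteristic $0$ are negative. De Jong \cite{blog} showed that $\H^1(X^h,\O)\ne0$ for the projective line over a complete discrete valuation ring of characteristic $0$, and this gives non-algebraizable vector bundles \cite[Example 4.4.1]{GHGA}. Gongyo, Kato and Uchiba \cite{GKU} showed that Theorem B fails in mixed characteristic, answering a question of \cite{Dev}. The cohomological comparison theorems of \cite{Dev,GHGA} in characteristic $p$ use that the sheaves involved are torsion. Our sheaves $\K_r$ are sheaves of $\Q$-vector spaces in every characteristic, so that method does not apply to them.

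Theorem~\ref{thm:main} is easy in the two extreme codimensions. For divisors over a complete base it follows from formal GAGA, and zero-cycles lift by Hensel's lemma. Much finer restriction and algebraization theorems for zero-cycles are proved in \cite{KEW,Lud}. We know of no earlier result of this kind for arbitrary $X$ in the intermediate codimensions.

Our tools have the following sources. Specialization of motives and the use of logarithm motives to express monodromy are due to Ayoub \cite{Ay07,Ay14}. Weight complexes of motives and pure functors are due to Bondarko \cite{Bon10,Bon21}, and have been combined with monodromy in \cite{BGV}. The approximation by motives of \'etale schemes in Lemma~\ref{lem:factor} is in the spirit of \cite{AZ}. Lemma~\ref{lem:index} uses the positivity argument of Rapoport--Zink \cite{RZ} and Ito \cite{Ito}; the map in that lemma is also studied in \cite[\S4]{Liu}.

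We do not prove the conjectures in Corollary~\ref{cor:var}. The infinitesimal lifts constructed in \cite{BEKp,BEK0,Mor} are not known to give Henselian ones, and the corollary shows that constructing Henselian lifts is all that remains. We also leave open:

\begin{question}
Can algebraic equivalence be replaced by rational equivalence in Theorem~\ref{thm:main} for an arbitrary residue field?
\end{question}

\section{Cycles on Henselian schemes and on motives}\label{sec:cycles}

Our notation for motives, and the standard facts (M1)--(M6) that we use about them, are collected in the \hyperref[sec:appendix]{Appendix}.

\subsection{Definitions}

For a scheme $T$, let $\K_{r,T}$ be the \'etale sheaf associated to $U\mapsto K_r^M(\O(U))\otimes\Q$. If $T$ is regular, the motivic complex $\Q(r)$ has no cohomology sheaves above degree $r$, and its cohomology sheaf in degree $r$ is $\K_{r,T}$ \cite{Sou,NS}. This gives a natural map
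$$\CH^r(T)=\H^{2r}(T,\Q(r))\to\H^r(T_{\et},\K_r).$$
If $T$ is smooth over a field, this map is an isomorphism, and $\H^n(T_{\et},\K_r)=0$ for $n>r$. This follows from the Gersten resolution \cite{Ker} and the agreement of Zariski and \'etale cohomology for homotopy invariant sheaves of $\Q$-vector spaces with transfers.

Let $\iota:X_0\to X$ be a closed immersion and $X^h$ the Henselization along it. The h-\'etale site of $X^h$ is equivalent to $(X_0)_{\et}$, and its structure sheaf is $\iota^{-1}\O_{X_{\et}}$ \cite[Section 5.3]{Dev}. Its Milnor $K$-sheaf is therefore $\K_{r,X^h}=\iota^{-1}\K_{r,X}$.

\begin{definition}
The {\bf Chow group of $X^h$} is $\CH^r(X^h)=\H^r((X_0)_{\et},\iota^{-1}\K_{r,X})$.
\end{definition}

This group is contravariant in the pair $(X,X_0)$. By the limit theorem for \'etale cohomology, it takes cofiltered limits of Noetherian pairs with affine transition maps to colimits. It receives a map from the corresponding Zariski cohomology group, so Theorem~\ref{thm:main} applies to Zariski classes as well.

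\subsection{Algebraic equivalence for mixed motives}

Let $k$ be a field with absolute Galois group $G_k$. A cycle class over $k$ is {\bf algebraically trivial} if a nonzero multiple of it is algebraically equivalent to zero over $\ol k$. Correspondences preserve this property. For a Chow motive $P$ we may therefore define $C(P)$ as the quotient of $\Hom(\one,P)$ by the algebraically trivial classes. Put $\ol C(P)=C(P_{\ol k})$, so that $C(P)=\ol C(P)^{G_k}$.

\begin{definition}
For $W\in\DM_c(k)$ with weight complex $P_\bullet$, put
$$\A^n(W)=\H_{-n}(C(P_\bullet)),\qquad \ol\A^n(W)=\H_{-n}(\ol C(P_\bullet)).$$
\end{definition}

By (M3) these are functors which take exact triangles to long exact sequences. Taking invariants is exact on discrete rational Galois modules, so $\A^n=(\ol\A^n)^{G_k}$.

Let $(W_m)$ be a weight tower of $W$. A morphism $x:\one\to W$ lifts to $W_0$, since $\Hom(\one,P_m[m])=0$ for $m>0$. The image $x_0:\one\to P_0$ of a lift is a cycle in the weight complex. Two lifts give cycles which differ by a boundary. We obtain a class $[x]\in\A^0(W)$, which is natural in $W$ by (M3).

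In the next lemma $\KM_k$ is the object representing Milnor $K$-cohomology, as in (M4).

\begin{lemma}\label{lem:algtriv}
Let $Z$ be smooth and projective over $k$, and put $Q=h(Z)\otimes\KM_k(r)[2r]$. Let $W\in\DM_c(k)$, and consider morphisms $x:\one\to W$ and $v:W\to Q$. If $[x]=0$, then $vx\in\Hom(\one,Q)=\CH^r(Z)$ is algebraically trivial.
\end{lemma}
\begin{proof}
By duality and (M4), every Chow motive $P$ satisfies
$$\Hom(P,Q[n])=0\ \text{ for }n>0,\qquad \Hom(P,Q)=\Hom(P,h(Z)(r)[2r]).$$
The first formula gives $\Hom(W_{-1},Q)=0$. So $v|_{W_0}$ factors through a morphism $v_0:P_0\to Q$, and $vx=v_0x_0$. The second formula shows that $v_0$ is a correspondence.

The differential $d:P_1\to P_0$ factors through $W_0$, and $P_1\to W_0\to W$ is zero. Hence $v_0d=0$. By hypothesis $x_0=dy+z$ with $y\in\Hom(\one,P_1)$ and $z$ algebraically trivial. Then $vx=v_0z$ is algebraically trivial.
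\end{proof}

\section{Specialization of motives}\label{sec:spec}

In Sections~\ref{sec:spec} and~\ref{sec:lift}, $R$ is a complete discrete valuation ring with fraction field $K$, whose residue field $k$ is finitely generated over its prime field. Let $i$ and $j$ be the inclusions of the closed and generic points of $\spec(R)$, and also their base changes. The functor
$$\chi=i^*j_*:\DM(K)\to\DM(k)$$
preserves colimits, Tate twists and constructible objects. Absolute purity gives a triangle
\begin{equation}\label{eq:purity}\tag{$\dagger$}
\one\to\chi\one\xrightarrow{\ \partial\ }\one(-1)[-1].
\end{equation}
For $\beta:\one\to M$ in $\DM(K)$, let $\widetilde\beta$ be the composite $\one\to\chi\one\to\chi M$.

Fix a nonzero element $t$ of the maximal ideal of $R$. Multiplication by its class $\{t\}:\one\to\one(1)[1]$ gives a natural transformation
$$\theta:\chi M\to\chi M(1)[1].$$
The composite $\one\to\chi\one\xrightarrow{\partial\theta}\one$ is multiplication by the valuation of $t$, for a suitable choice of the sign of $\partial$.

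\subsection{Semistable schemes}

Let $f:\Y\to\spec(R)$ be projective and strictly semistable of relative dimension $e$. Let $Y_a$ be the components of its closed fiber $Y$, and put $Y_I=\bigcap_{a\in I}Y_a$.

\begin{lemma}\label{lem:strata}
Let $E\in\DM(K)$ be a finite iterated extension of Tate twists of $\one$. Then $\chi(h(\Y_K)\otimes E)$ is a finite iterated extension of objects
$$h(Y_{I\cup J})(-|J|)[1-|I|-|J|]\otimes\chi E,$$
where $I,J$ are sets of components and $I\ne\emptyset$.
\end{lemma}
\begin{proof}
For a closed subscheme $Z\subset\Y$, write $\one_Z$ for the direct image of the unit of $Z$. Put $F=j_*f^*E$ and $G=f^*j_*E$. By proper base change, the object in question is the direct image of $F|_Y$ in $\DM(k)$. By Mayer--Vietoris for closed covers, $F|_Y$ is an iterated extension of the direct images of the $F|_{Y_I}[1-|I|]$.

Fix $I$ and $a\in I$. Let $g$ be the inclusion of $\Y\setminus\bigcup_{b\ne a}Y_b$ into $\Y$. This open subscheme is smooth over $R$ and contains $\Y_K$. Smooth base change therefore gives $F=g_*g^*G$. By absolute purity, $g_*\one$ is an iterated extension of the objects $\one_{Y_J}(-|J|)[-|J|]$ with $a\notin J$, where $Y_\emptyset=\Y$.

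We claim that the natural map $g_*\one\otimes G\to g_*g^*G$ is an isomorphism on $Y_a$. By localization and purity on $\spec(R)$, the object $G$ is an iterated extension of twists and shifts of $\one_{\Y}$ and $\one_Y$. It suffices to treat these two objects. For $\one_{\Y}$ the claim is clear. For $\one_Y$ the map is the base change map $(g_*\one)|_{Y_a}\to g_{a*}\one$, where $g_a$ is the restriction of $g$ over $Y_a$. This is an isomorphism by purity, since $Y_a$ is transversal to every $Y_J$ with $a\notin J$.

Finally, $G|_Y$ is the pullback of $\chi E$. Restricting to $Y_I$ and applying the projection formula proves the lemma.
\end{proof}

\begin{remark}\label{rmk:reduce}
By (M2), every effective Chow motive over $K$ is a summand of a finite sum of objects $\pi_*P'$. Here $\pi:\spec(K')\to\spec(K)$ is a finite extension, and $P'=h(\Y_{K'})$ with $\Y$ projective and strictly semistable over the valuation ring of $K'$. Let $\chi'$ be the specialization functor of $K'$, and $\kappa$ the map of closed points. Proper base change and the projection formula give
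$$\chi(\pi_*P'\otimes E)=\kappa_*\chi'(P'\otimes\pi^*E).$$
The functor $\kappa_*$ preserves Chow motives and connective objects, and $\A^n\circ\kappa_*=\A^n$. This lets us assume $K'=K$ in Propositions~\ref{prop:residue} and~\ref{prop:pure}. It is the reason why $t$ is not required to be a uniformizer.
\end{remark}

\subsection{The residue map for Milnor \texorpdfstring{$K$}{K}-cohomology}

\begin{proposition}\label{prop:residue}
There is a morphism $\partial:\chi\KM_K(1)[1]\to\KM_k$ which is compatible with $\partial:\chi\one(1)[1]\to\one$ under the maps $\one\to\KM_K$ and $\one\to\KM_k$.
\end{proposition}
\begin{proof}
We will show that $\chi$ preserves connective objects. Then $\chi(\tau_{\ge1}\one)(1)[1]$ is $1$-connective, so it has no nonzero map to $\KM_k=\tau_{\le0}\one$. Hence $\chi\one(1)[1]\to\one\to\KM_k$ factors through $\chi\KM_K(1)[1]$, as required.

Over a perfect field, let $\mathcal C$ be the class generated under colimits, extensions and summands by the $M(Z)(n)[n]$ with $Z$ smooth and projective and $n\in\Z$. We check by induction on $\dim U$ that $M(U)\in\mathcal C$ for all smooth $U$, so that $\mathcal C$ is the class of connective objects. If $U'\subset U$ is dense and open, the cone of $M(U')\to M(U)$ is an iterated extension of objects $M(Z)(c)[2c]$, with $c\ge1$ and $Z$ smooth of smaller dimension. Both the cone and its shift by $[-1]$ lie in $\mathcal C$. So $M(U)\in\mathcal C$ if and only if $M(U')\in\mathcal C$. By \cite[Theorem 4.1]{dJ}, some $U'$ has a finite \'etale cover $U''$ which is dense and open in a smooth projective variety. As $M(U')$ is a summand of $M(U'')$, the induction is complete.

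By Remark~\ref{rmk:reduce}, it now suffices to show that $\chi M(\Y_K)=\chi h(\Y_K)(e)[2e]$ is connective. We apply Lemma~\ref{lem:strata} with $E=\one$. If $s=|I\cup J|-1$, then $Y_{I\cup J}$ has dimension $e-s$, and the corresponding piece is
$$M(Y_{I\cup J})(s-|J|)[s-|J|][s+1-|I|]\otimes\chi\one.$$
This is connective, because $s+1\ge|I|$ and $\chi\one$ is connective by (\ref{eq:purity}).
\end{proof}

\subsection{Logarithm motives}

Let $L_1\in\DM(K)$ be the fiber of $\{t\}:\one\to\one(1)[1]$, and put $L_q={\rm Sym}^qL_1$ for $q\ge0$; see \cite[\S3.6]{Ay07}. The motive $L_q$ is an iterated extension of $\one,\one(1),\dots,\one(q)$, with an augmentation $\varepsilon_q:L_q\to\one$. For $q\ge1$, the filtration of a symmetric power gives a triangle
$$L_{q-1}(1)\to L_q\xrightarrow{\varepsilon_q}\one\xrightarrow{\delta_q}L_{q-1}(1)[1],$$
in which $\varepsilon_{q-1}\delta_q$ is a nonzero rational multiple of $\{t\}$. In particular
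\begin{equation}\label{eq:kill}
\{t\}\circ\varepsilon_q=0\qquad\text{for }q\ge1.
\end{equation}

\begin{lemma}\label{lem:log}
There is an exact triangle $\one(q)\to\chi L_q\xrightarrow{\partial\varepsilon_q}\one(-1)[-1]$.
\end{lemma}
\begin{proof}
Let $F_q$ be the fiber of $\partial\varepsilon_q$. Then $F_0=\one$ by (\ref{eq:purity}). For $q\ge1$, the object $F_q$ is the pullback of $\chi L_q\to\chi\one$ along $\one\to\chi\one$. It is therefore the fiber of $\widetilde\delta_q:\one\to\chi L_{q-1}(1)[1]$. The composite $\partial\varepsilon_{q-1}\widetilde\delta_q$ is a nonzero scalar, since $t$ has nonzero valuation. So $\widetilde\delta_q$ is a split injection with cone $F_{q-1}(1)[1]$, and $F_q\simeq F_{q-1}(1)$.
\end{proof}

\section{Lifting classes of weight zero}\label{sec:lift}

We will first treat pure motives, where we can compute in $\ell$-adic cohomology, and then pass to mixed motives by induction on a weight tower. Fix a prime $\ell$ invertible in $k$. We omit Tate twists on graded pieces of weight filtrations.

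\subsection{Monodromy between the extreme weights}

\begin{lemma}\label{lem:index}
Let $\Y$ be projective and strictly semistable over $R$, and put $V^q=\H^q(\Y_{\ol K},\Q_\ell)$. Then $N^q:\gr_{2q}V^q\to\gr_0V^q$ is bijective.
\end{lemma}
\begin{proof}
We use the notation of (M6), and may assume $1\le q\le e$. The weight spectral sequence identifies $N^q$, up to a nonzero scalar, with the natural map
\begin{equation}\label{eq:harmonic}
\{c\in\H^0(Y^{(q)}):\ \rho c=0,\ \tau c=0\}\longrightarrow\H^q\big(\H^0(Y^{(\bullet)}),\rho\big).
\end{equation}
Let $\lambda$ be an ample class on $\Y$. The form $\langle c,c'\rangle=\int_{Y^{(q)}}cc'\lambda^{e-q}$ is positive definite on the $\Q$-valued elements of $\H^0(Y^{(q)})$. For $b\in\H^0(Y^{(q-1)})$ we have
\begin{equation}\label{eq:adjoint}
\langle\rho b,c\rangle=\int_{Y^{(q-1)}}b\cdot\tau c\cdot\lambda^{e-q}.
\end{equation}
Thus $\tau c=0$ implies that $c$ is orthogonal to all coboundaries. The space of coboundaries is defined over $\Q$, so the form is nondegenerate on it. Hence (\ref{eq:harmonic}) is injective.

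The target of (\ref{eq:harmonic}) is spanned by $\Q$-valued cocycles $c$ which are orthogonal to all coboundaries. For such $c$ we show that the $\Q$-divisor class $D=\tau c$ on $Y^{(q-1)}$ vanishes in cohomology. By (\ref{eq:adjoint}), $D\cdot\lambda^{e-q}=0$ on each component. If $q=e$, the components are curves and we are done. If $q<e$, then $\rho\tau c=-\tau\rho c=0$, so
$$\int_{Y^{(q-1)}}D^2\lambda^{e-q-1}=\int_{Y^{(q)}}c\cdot\rho\tau c\cdot\lambda^{e-q-1}=0.$$
By the Hodge index theorem, each component contributes a nonpositive number to the left side, and contributes zero only if $D$ is numerically trivial on it. So $D$ is numerically trivial. For divisors this implies homological triviality.
\end{proof}

\subsection{Pure motives}

For $M\in\DM_c(K)$, define
$$B^n(M)=\A^n(\chi M),\qquad
\Phi_q^n(M)=\begin{cases}\Hom(\one,M[n])&q=0,\\ \A^n(\chi(M\otimes L_q))&q\ge1.\end{cases}$$
These functors take triangles to long exact sequences. There are natural transformations $\nu_q:\Phi_q^n\to B^n$, compatible with shifts. They are given by $\nu_0(\beta)=[\widetilde\beta]$, and by $\varepsilon_q$ for $q\ge1$.

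\begin{proposition}\label{prop:pure}
Let $P$ be an effective Chow motive over $K$, and let $q\ge0$. Then:
\begin{enumerate}[(i)]
\item $B^n(P)=0$ for $n<0$, and $\Phi_q^n(P)=0$ for $n<q$;
\item $\nu_q:\Phi_q^q(P)\to B^q(P)$ is bijective.
\end{enumerate}
\end{proposition}
\begin{proof}
By Remark~\ref{rmk:reduce} we may assume $P=h(\Y_K)$ with $\Y$ strictly semistable.

We first compare with $\ell$-adic cohomology. For $W\in\DM_c(k)$, the cycle class map and (M5) give natural maps
$${\rm cl}^n:\ol\A^n(W)\otimes\Q_\ell\to\gr_0\H^n_\ell(W).$$
Consider the following condition on $W$:
\begin{quote}
$(\star)$ both sides vanish for $n<q$, the map ${\rm cl}^q$ is bijective, and the map ${\rm cl}^{q+1}$ is injective.
\end{quote}
It is preserved by extensions, by the five lemma. We claim that $\chi(P\otimes L_q)$ satisfies $(\star)$.

Let $W=h(Z)(s)[m]$ with $Z$ smooth and projective. Then both sides vanish unless $n=2s-m$ and $s\ge0$, and in that degree ${\rm cl}^n$ is the cycle class map in codimension $s$. By Lemmas~\ref{lem:strata} and~\ref{lem:log}, $\chi(P\otimes L_q)$ is an iterated extension of such objects. Each of them has either $s<0$, or
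$$s=q-|J|,\qquad m=1-|I|-|J|.$$
In the second case $2s-m=q+s+|I|-1\ge q+s$. So nothing occurs in degrees below $q$, only $s=0$ occurs in degree $q$, and only $s\le1$ occurs in degree $q+1$. The cycle class map is bijective in codimension $0$. It is injective on the N\'eron--Severi group tensored with $\Q_\ell$. This proves the claim.

Part (i) follows, since also $\Hom(\one,P[n])=0$ for $n\ne0$.

For (ii), we compute $\gr_0\H^q_\ell(\chi(P\otimes L_q))$. Put $V^n=\H^n(\Y_{\ol K},\Q_\ell)$, and let $\Lambda$ be the realization of $L_q$. Inertia acts unipotently on $V^n\otimes\Lambda$, so its cohomology is the kernel and cokernel of
$$N:V^n\otimes\Lambda\to V^n\otimes\Lambda(-1).$$
The graded pieces of $\Lambda$ are $\Q_\ell(c)$ for $0\le c\le q$. Since $t$ has nonzero valuation, $N$ acts on $\Lambda$ as a single Jordan block. The weights of $V^n$ are nonnegative. Hence on $\gr_0$ the map above is
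$$\bigoplus_{c=0}^q\gr_{2c}V^n\to\bigoplus_{c=1}^q\gr_{2c-2}V^n,\qquad
(v_c)\mapsto(Nv_c+a_cv_{c-1}),$$
with nonzero constants $a_c$. This map is surjective. An element of its kernel is determined by $v_q$, which is arbitrary, and then $v_0$ is a fixed nonzero multiple of $N^qv_q$.

By the Hochschild--Serre spectral sequence, the map
$$\gr_0\H^q_\ell(\chi(P\otimes L_q))\to\gr_0\H^q_\ell(\chi P)$$
induced by $\varepsilon_q$ is therefore a nonzero multiple of $N^q:\gr_{2q}V^q\to\gr_0V^q$. It is bijective by Lemma~\ref{lem:index}. The map ${\rm cl}^q$ is bijective for the source by $(\star)$. It is bijective for the target too, because all the pieces of $\chi P$ have $s\le0$. So $\varepsilon_q$ induces an isomorphism on $\ol\A^q$. Taking $G_k$-invariants proves (ii) for $q\ge1$.

For $q=0$, the same comparison gives $B^0(P)\otimes\Q_\ell=(V^0)^{G_K}$. This equals $\Hom(\one,P)\otimes\Q_\ell$, since both are the locally constant functions on $\Y_K$.
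\end{proof}

\begin{remark}
The proof uses the cycle class map only in codimensions $0$ and $1$, and monodromy only between the extreme weights. This is why it needs neither the standard conjectures nor the weight-monodromy conjecture.
\end{remark}

\subsection{Cohomological motives}

We can now prove the local invariant cycle theorem on which Theorem~\ref{thm:main} rests.

\begin{theorem}\label{thm:invariant}
Let $M\in\DM_c(K)$ be cohomological, and let $\gamma:\one\to\chi M$ be a morphism. Then there is a morphism $\beta:\one\to M$ such that
$$[\theta(\gamma-\widetilde\beta)]=0\quad\text{in }\A^0(\chi M(1)[1]).$$
\end{theorem}
\begin{proof}
By (\ref{eq:kill}), $\theta$ kills the image of $\nu_q$ for every $q\ge1$. So it suffices to prove that
\begin{equation}\label{eq:span}
B^0(M)=\sum_{q\ge0}\nu_q\big(\Phi_q^0(M)\big).
\end{equation}
Choose a weight tower $(M_m)$ of $M$ in which all the $P_m$ are effective. We prove (\ref{eq:span}) for $M_m$ by induction on $m$. For $m<0$ we have $B^0(M_m)=0$ by Proposition~\ref{prop:pure}(i).

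Let $m\ge0$ and $b\in B^0(M_m)$. By Proposition~\ref{prop:pure}(ii), the image of $b$ in $B^m(P_m)$ is $\nu_m(c)$ for some $c\in\Phi_m^m(P_m)$. We wish to lift $c$ in the exact sequence
$$\Phi_m^0(M_m)\to\Phi_m^m(P_m)\to\Phi_m^1(M_{m-1}).$$
For $n\le m-2$ we have $\Phi_m^1(P_n[n])=\Phi_m^{n+1}(P_n)=0$, by Proposition~\ref{prop:pure}(i). Hence $\Phi_m^1(M_{m-2})=0$, and the map
$$\Phi_m^1(M_{m-1})\to\Phi_m^m(P_{m-1})$$
is injective. The obstruction to lifting $c$ maps to $dc$, where $d$ is the differential of the weight complex. Now $\nu_m(dc)=d\,\nu_m(c)=0$, because $\nu_m(c)$ lifts to $b$. Applying Proposition~\ref{prop:pure}(ii) to $P_{m-1}$ gives $dc=0$.

So $c$ lifts to some $c'\in\Phi_m^0(M_m)$. The difference $b-\nu_m(c')$ comes from $B^0(M_{m-1})$, to which the inductive hypothesis applies.
\end{proof}

\section{Algebraization of Henselian cycles}\label{sec:alg}

\subsection{Discrete valuation rings}

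Let $R$ be as in Section~\ref{sec:spec}, and now take $t$ to be a uniformizer. Let $f:X\to\spec(R)$ be smooth and projective, with closed fiber $f_0:X_0\to\spec(k)$. Put
$$Q_K=h(X_K)\otimes\KM_K(r)[2r],\qquad Q_k=h(X_0)\otimes\KM_k(r)[2r].$$
Then $\Hom(\one,Q_K)=\CH^r(X_K)$ and $\Hom(\one,Q_k)=\CH^r(X_0)$. Smooth and proper base change give $\chi Q_K=h(X_0)\otimes\chi\KM_K(r)[2r]$. So Proposition~\ref{prop:residue} provides a morphism $\partial:\chi Q_K(1)[1]\to Q_k$. Since $t$ is a uniformizer,
\begin{equation}\label{eq:unit}
\text{the composite }\ \one\to\chi\KM_K\xrightarrow{\partial\theta}\KM_k\ \text{ is the canonical map.}
\end{equation}

The following lemma is where we use that the neighborhood is Henselian rather than formal.

\begin{lemma}\label{lem:factor}
For every $\alpha\in\CH^r(X^h)$ there are a cohomological motive $M\in\DM_c(K)$ and morphisms $u:M\to Q_K$ and $\gamma:\one\to\chi M$ such that
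$$\alpha|_{X_0}=\partial\theta\circ\chi(u)\circ\gamma.$$
\end{lemma}
\begin{proof}
For a motive $E$ over a scheme, let $\sigma E$ be the complex of sheaves $U\mapsto{\rm RHom}(M(U),E)$ on its small \'etale site. For $E\in\DM(X)$ there is a natural map $i^{-1}\sigma E\to\sigma i^*E$. By \'etale descent it induces a map, natural in $E$,
$$c_E:\H^r(X_0,i^{-1}\sigma E)\to\Hom(\one,i^*E[r]).$$

Take $E=f^*j_*\KM_K(r)[r]$. By smooth base change $f_*E[r]=j_*Q_K$, so the target of $c_E$ is $\Hom(\one,\chi Q_K)$. For $U$ \'etale over $X$ we have $\H^n(U,\sigma E)=\H^n(U_K,\K_r)$. In particular $\sigma E$ has no cohomology in negative degrees, and restriction of symbols defines a map $\K_{r,X}\to\sigma E$. Let $\alpha'\in\H^r(X_0,i^{-1}\sigma E)$ be the image of $\alpha$, and put $a=c_E(\alpha')$.

We check that $\partial\theta a=\alpha|_{X_0}$. The left side is obtained from $\alpha$ by the map of sheaves
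$$i^{-1}\K_{r,X}\to\sigma i^*E\xrightarrow{\partial\theta}\sigma\big(f_0^*\KM_k(r)[r]\big)=\K_{r,X_0}.$$
A symbol of units on $U$ comes from a morphism $\one\to\one(r)[r]$ in $\DM(U)$. By (\ref{eq:unit}), this map of sheaves sends it to its reduction. Symbols generate the source, so the map is the restriction map, as required.

Next let $\mathcal D\subset\DM(X)$ be the localizing subcategory generated by the compact objects $M(U)$, for $U$ affine and \'etale over $X$. No Tate twists are allowed here. The inclusion of $\mathcal D$ has a right adjoint. The counit $E'\to E$ induces an isomorphism $\sigma E'\simeq\sigma E$, so $a$ comes from $\Hom(\one,i^*E'[r])$.

The object $E'$ is a filtered colimit of objects of the thick subcategory generated by the $M(U)$. The functor $i^*$ preserves colimits, and $\one$ is compact in $\DM(X_0)$. Hence there is a map $F\to E$, with $F$ in that thick subcategory, such that $a$ comes from an element
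$$a_F\in\Hom(\one,i^*F[r])=\Hom(\one,i^*f_*F[r]).$$

Put $M=j^*f_*F[r]$, and let $u:M\to Q_K$ be induced by $F\to E$. Let $\gamma$ be the image of $a_F$ under $i^*f_*F[r]\to\chi M$. Then $\chi(u)\gamma=a$.

It remains to see that $M$ is cohomological. For $g:U\to X$ \'etale we have $M(U)=g_!\one$. Since $f$ is proper, $j^*f_*M(U)$ is the fiber of $h(\ol U)\to h(\ol U\setminus U_K)$, for any projective compactification $\ol U$ of $U_K$. This is cohomological, and hence so is $M$.
\end{proof}

\begin{proposition}\label{prop:dvr}
Theorem~\ref{thm:main} holds when $A=R$ is a complete discrete valuation ring with finitely generated residue field.
\end{proposition}
\begin{proof}
Choose $M,u,\gamma$ by Lemma~\ref{lem:factor}, and then $\beta$ by Theorem~\ref{thm:invariant}. Extend the class $u\beta\in\CH^r(X_K)$ to a class $\zeta\in\CH^r(X)$ by taking closures. Regard $\zeta$ as a morphism $\one\to\one(r)[2r]$ in $\DM(X)$. Then $\chi(u)\widetilde\beta$ is the image of $\zeta|_{X_0}$ under $\one\to\chi\KM_K$. By (\ref{eq:unit}), we get $\partial\theta\chi(u)\widetilde\beta=\zeta|_{X_0}$.

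Since $\theta$ is natural, $\alpha|_{X_0}-\zeta|_{X_0}$ is the composite
$$\one\xrightarrow{\ \theta(\gamma-\widetilde\beta)\ }\chi M(1)[1]\xrightarrow{\ \partial\circ\chi(u)\ }Q_k.$$
The first morphism has class zero in $\A^0$. The composite is therefore algebraically trivial by Lemma~\ref{lem:algtriv}.
\end{proof}

\subsection{Henselian regular local rings}

We pass to a general base by specializing to a valuation and returning through a Hilbert scheme.

\thmmain
\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $X$ is connected and that $A$ is not a field. The ring $A$ is the filtered colimit of the Henselizations of its finitely generated subrings at the primes below its maximal ideal. Their images in $A$ are excellent Henselian local domains with finitely generated residue fields, and their union is $A$. So $X$ and $\alpha$ descend to a smooth projective scheme $X'$ and a class $\alpha'$ over one such subring $A'$, which we may assume is not a field. Let $\xi$ be the restriction of $\alpha'$ to the closed fiber. We use the same letter for its base changes.

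Normalize the blow-up of the maximal ideal of $A'$, and let $R$ be the completed local ring at a generic point of the exceptional divisor. Then $A'\to R$ is injective and local, and $R$ is a complete discrete valuation ring with finitely generated residue field. The proof of Proposition~\ref{prop:dvr} gives a cycle $\sum n_a[Z_a]$ on $X'_R$, with each $Z_a$ integral and flat over $R$, whose closed fiber is algebraically equivalent to $\xi$.

The $Z_a$ define an $R$-point of a product of Hilbert schemes of $X'/A'$. Let $T$ be the reduced closure of its image. Then $T$ is integral, and is projective and surjective over $\spec(A')$. It carries flat families $\mathcal Z_a\subset X'_T$. These are integral, so their fibers have pure codimension $r$. For a point $y$ of $T$ with values in a field, put $z_y=\sum n_a[\mathcal Z_{a,y}]$.

We claim that $z_y$ is algebraically equivalent to $\xi$ for every geometric point $y$ of the closed fiber $T_0$. This holds for the point given by the closed point of $\spec(R)$, and hence on one geometric connected component of $T_0$. The scheme $T_0$ is connected, because $T$ is connected and proper over the Henselian ring $A'$. So the Galois group of the residue field of $A'$ permutes its geometric connected components transitively. This group fixes $\xi$, and the claim follows.

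The generic fiber of $T_A\to\spec(A)$ is nonempty. Let $T'\subset T_A$ be the reduced closure of one of its closed points. Then $T'\to\spec(A)$ is projective and generically finite, of some degree $n$. Write $p$ for this map and its base changes, and put
$$\zeta=\frac1n\,p_*\sum n_a[\mathcal Z_a\times_TT']\in\CH^r(X).$$
Restriction to $X_0$ is the Gysin map $s^!$ of the closed point $s$ of $\spec(A)$, which is regularly embedded. It commutes with proper pushforward and flat pullback \cite[Theorem 6.2 and \S20.1]{Ful}. So $s^![T']=\sum m_y[y]$ is a zero-cycle of degree $n$ on the closed fiber of $T'$, and
$$\zeta|_{X_0}=\frac1n\sum_y m_y\,p_*z_y.$$
By the claim, $p_*z_y$ is algebraically equivalent to $\deg(y)\,\xi$. Hence $\zeta|_{X_0}$ is algebraically equivalent to $\xi=\alpha|_{X_0}$.
\end{proof}

\subsection{Applications}

\corfinite
\begin{proof}[Proof of Corollary~\ref{cor:finite}]
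By the long exact sequence, the kernel of the second map is the image of $\CH^r(X^h)$. Algebraically trivial cycles are images of points of Jacobians under correspondences. Over $\ol{\mathbf F}_p$ these points are torsion, so every algebraically trivial class in $\CH^r(X_0)$ is zero. By Theorem~\ref{thm:main}, $\CH^r(X^h)$ and $\CH^r(X)$ thus have the same image.
\end{proof}

\corvar
\begin{proof}[Proof of Corollary~\ref{cor:var}]
Algebraically trivial classes are homologically trivial, which gives the first assertion. We identify $K_0$ with the sum of the Chow groups by the Chern character. Each conjecture then says that certain de Rham or crystalline cycle classes on $X_0$ lie in the image of $\CH^r(X)$.
\end{proof}

Theorem~\ref{thm:main} also applies to tubular neighborhoods of subvarieties which are not fibers.

\begin{corollary}\label{cor:lef}
Let $X\subset\P^n$ be a smooth connected projective variety over an algebraically closed field, let $Y$ be a smooth hyperplane section, and let $X^h$ be the Henselization along $Y$. If $2r\ne\dim Y$, then $\CH^r(X)$ and $\CH^r(X^h)$ have the same image in $\H^{2r}(Y,\Q_\ell(r))$, for any $\ell$ different from the characteristic.
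\end{corollary}
\begin{proof}
We may assume that $X$ spans $\P^n$. Let $\mathcal H\subset X\times\check\P^n$ be the universal hyperplane section, and let $U\subset\check\P^n$ be the open set over which it is smooth. By the weak and hard Lefschetz theorems, $\H^{2r}(X)$ surjects onto $\H^{2r}$ of every smooth hyperplane section. The local system formed by the latter groups on $U$ is therefore constant.

Let $\alpha\in\CH^r(X^h)$, and let $c$ be the constant section whose value at $[Y]$ is the class of $\alpha|_Y$. The projection $\mathcal H\to X$ maps the fiber over $[Y]$ isomorphically to $Y$. So $\alpha$ pulls back to the Henselization along that fiber. We apply Theorem~\ref{thm:main} over the Henselian local ring of $U$ at $[Y]$, and spread out. This gives a cycle over a connected \'etale neighborhood of $[Y]$ whose fiberwise class is $c$.

This neighborhood is finite over a dense open subset of $U$. Push the cycle forward there, divide by the degree, and take the closure in $\mathcal H$. The resulting class $\zeta\in\CH^r(\mathcal H)$ has fiberwise class $c$ generically, and hence on all of $U$.

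Since $\mathcal H$ is a projective bundle over $X$, we can write $\zeta=\sum_m\zeta_m\eta^m$, with $\zeta_m\in\CH^{r-m}(X)$ and $\eta$ the hyperplane class of $\check\P^n$. As $\eta$ vanishes on the fiber over $[Y]$, the classes of $\zeta_0|_Y$ and $\alpha|_Y$ agree.
\end{proof}

\section{Appendix: Motives}\label{sec:appendix}

Here we state the results from the literature on motives that are used above. The base schemes for motives are separated, excellent and of finite dimension.

\medskip\noindent{\bf (M1) The six operations} \cite[Sections 14--16]{CD19}.
Let $\DM(T)$ be the stable $\infty$-category of Beilinson motives over $T$, with unit $\one$. It is compactly generated by the Tate twists of the motives $M(U)$ of smooth $T$-schemes of finite type. Its compact objects, also called constructible, form the subcategory $\DM_c(T)$. These categories have the six operations, localization, smooth and proper base change, the projection formula, \'etale hyperdescent and absolute purity. Direct images under morphisms of finite type preserve colimits and constructibility. For regular $T$, the group $\Hom(\one,\one(r)[n])$ is the Adams eigenspace $K_{2r-n}(T)^{(r)}$. For $n=2r$ it is $\CH^r(T)$ \cite{GS}.

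\medskip\noindent{\bf (M2) Motives over a field.}
For a field $F$, the category $\DM(F)$ is unchanged by purely inseparable extensions, and is Voevodsky's category for the perfect closure. In (M2)--(M4) we may therefore assume $F$ is perfect. For $p:Z\to\spec(F)$ projective, put $h(Z)=p_*\one$. If $Z$ is smooth of dimension $e$, then $h(Z)$ is dual to $M(Z)=h(Z)(e)[2e]$.

A {\bf Chow motive} is a summand of a finite sum of objects $h(Z)(s)[2s]$ with $Z$ smooth and projective. We call it {\bf effective} if we can take all $s=0$. Morphisms of Chow motives are correspondences, and $\Hom(P,P'[n])=0$ for $n>0$.

A motive is {\bf cohomological} if it lies in the thick subcategory generated by the $h(Z)$ with $Z$ projective. This subcategory is dual to the category of effective geometric motives, and is generated by the $h(Z)$ with $Z$ smooth and projective \cite{Bon11}. For an alteration $Z'\to Z$ of smooth projective varieties, $h(Z)$ is a summand of $h(Z')$. Over a complete discretely valued field, every projective variety has an alteration with a projective strictly semistable model over a finite extension \cite[Theorem 6.5]{dJ}.

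\medskip\noindent{\bf (M3) Weight complexes} \cite{Bon10,Bon11}, \cite[\S\S1.3, 2.1]{Bon21}.
Every $M\in\DM_c(F)$ has a {\bf weight tower}: a sequence of triangles
$$M_{m-1}\to M_m\to P_m[m]$$
with $P_m$ Chow motives, $M_m=0$ for $m\ll0$ and $M_m=M$ for $m\gg0$. If $M$ is cohomological, the $P_m$ may be taken effective. The connecting maps give a complex $d:P_m\to P_{m-1}$, the {\bf weight complex}. Every morphism of motives extends to their towers. For an additive functor $C$ from Chow motives to vector spaces, the groups $\H_*(C(P_\bullet))$ are independent of the tower, are functorial in $M$ and in $C$, and take triangles to long exact sequences.

\medskip\noindent{\bf (M4) Milnor $K$-cohomology} \cite{Deg}.
An object of $\DM(F)$ is {\bf connective} if it is generated under colimits and extensions by the $M(U)(n)[n]$, for $U$ smooth and $n\in\Z$. These objects form the nonnegative part of the homotopy $t$-structure, which we index homologically. Put $\KM_F=\tau_{\le0}\one$. For smooth $U$,
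$$\Hom(M(U),\KM_F(s)[s+n])=\H^n(U,\K_s),$$
where $\K_s=0$ for $s<0$. For $n=s$, the map $\one\to\KM_F$ induces Bloch's isomorphism of $\CH^s(U)$ with this group.

\medskip\noindent{\bf (M5) Realization} \cite{Ay14}, \cite[\S7.2]{CD16}.
Let $R$ be as in Section~\ref{sec:spec}. On constructible motives over schemes of finite type over $R$, there is a monoidal $\ell$-adic realization which commutes with the six operations. Over a field, write $\H^n_\ell$ for the cohomology of its geometric stalk. Thus $\H^n_\ell(\chi M)$ is the hypercohomology of the inertia group with coefficients in the realization of $M$.

Since $k$ is finitely generated, the Galois representations that occur have finite increasing weight filtrations with unramified pure graded pieces $\gr_w$, and $\gr_w$ is exact on them. For a Chow motive $P$ over $k$, the representation $\H^n_\ell(P)$ is pure of weight $n$ by Deligne's theorem. So for $W\in\DM_c(k)$ the spectral sequence of a weight tower degenerates at $E_2$, and
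$$\gr_0\H^n_\ell(W)=\H_{-n}\big(\H^0_\ell(P_\bullet)\big).$$

\medskip\noindent{\bf (M6) The weight spectral sequence} \cite{RZ}, \cite[\S2]{Sai}.
Let $\Y$ be projective and strictly semistable over $R$. Let $Y^{(a)}$ be the disjoint union of the $(a+1)$-fold intersections of components of its geometric closed fiber. Inertia acts unipotently on $\H^*(\Y_{\ol K},\Q_\ell)$, with logarithm $N$, and there is a Galois-equivariant spectral sequence
$$E_1^{a,b}=\bigoplus_{c\ge\max(0,-a)}\H^{b-2c}(Y^{(a+2c)},\Q_\ell(-c))\ \Longrightarrow\ \H^{a+b}(\Y_{\ol K},\Q_\ell).$$
It degenerates at $E_2$, and $E_2^{a,b}=\gr_b\H^{a+b}$. Up to signs, the components of $d_1$ are the alternating restriction map $\rho$ and its Poincar\'e transpose $\tau$, the alternating Gysin map. On $Y^{(a)}$ with $a\ge1$, the operator $\rho\tau+\tau\rho$ is multiplication by the class of the closed fiber, and so is zero. Up to a nonzero scalar, $N$ is induced by the identity maps between the common summands of $E_1^{a,b}$ and $E_1^{a+2,b-2}$.

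\end{document}
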